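\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\title[Stability of Serre--Green--Naghdi solitary waves]{On the nonlinear stability of solitary waves for the Serre--Green--Naghdi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the small-amplitude solitary waves of the classical Serre--Green--Naghdi equations are orbitally stable in the energy space. The perturbation is only assumed to have small energy. The estimate holds on the whole lifespan of the solution, and it requires no upper or lower bound on the depth and no bound on higher derivatives. We also show that the local energy of the perturbation is integrable in time, and that global solutions converge to a solitary wave. The main tool is a monotonicity formula which remains valid when the free surface comes arbitrarily close to the bottom.
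\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The equations}
The Serre--Green--Naghdi (SGN) system models long gravity waves over a flat bottom. In units where the gravity and the depth at rest are equal to $1$, it reads
\begin{subequations}\label{SGN}
\begin{gather}
h_t+[hu]_x=0,\qquad [hu]_t+\left[hu^2+\tfrac12h^2+\mathscr R\right]_x=0,\\
\mathscr R=\tfrac13h^3\left(-u_{tx}-uu_{xx}+u_x^2\right).
\end{gather}
\end{subequations}
Here $h$ is the depth and $u$ is the averaged horizontal velocity. This is the member $\beta=0$ of the family of equations of Clamond, Dutykh and Mitsotakis \cite{CDM}. Smooth solutions conserve the energy
\[
E=\int_\R\left(\tfrac12hu^2+\tfrac16h^3u_x^2+\tfrac12(h-1)^2\right)\ud x .
\]
For every $c>1$ there is a solitary wave $(h_c,u_c)(x-ct)$, given by
\begin{equation}\label{wave}
h_c(x)=1+(c^2-1)\sech^2\Big(\frac{\sqrt{3(c^2-1)}}{2c}\,x\Big),\qquad u_c=c\,\Big(1-\frac1{h_c}\Big).
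\end{equation}
We prove that these waves are nonlinearly stable when $c$ is close to $1$. To our knowledge, nonlinear stability was not known for any value of $c$. There are two obstacles.

The first one is that the Hessian of the energy--momentum functional at \eqref{wave} has infinitely many directions of each sign (see \cite{Li02}). The usual variational method therefore does not apply.

The second one is that the energy is very weak. For $\beta>0$, or with surface tension, the energy controls $h_x$ in $L^2$, so a small energy keeps the depth close to $1$. Guelmame used this fact to prove that solutions of small energy can break \cite{G22} and, with surface tension, to construct global weak solutions \cite{G24}. For \eqref{SGN}, a perturbation of arbitrarily small energy can make the depth arbitrarily small on a short interval. Since the pressure is nonlocal, this can change the pressure by an amount of order one on an interval of length one. Smallness of the energy thus does not make the nonlinear terms small.

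\subsection{Earlier results and similar equations}
Li \cite{Li01} proved the linear stability of the waves \eqref{wave} of small amplitude. Numerical evidence for nonlinear stability is given by Duch\^ene and Klein \cite{DK}.

For the Korteweg--de Vries (KdV) equation, asymptotic stability is due to Pego and Weinstein \cite{PW} in weighted spaces and to Martel and Merle \cite{MM} in the energy space. The lack of a variational characterisation was overcome for Fermi--Pasta--Ulam lattices by Friesecke and Pego \cite{FP} and Mizumachi \cite{Miz}, and for the Benney--Luke equation by Mizumachi, Pego and Quintero \cite{MPQ}. In these models the nonlinearity is a smooth map on the energy space. The proofs in \cite{Miz,MPQ} rely on this in order to compare the solution with a second, small solution. No such comparison is available for \eqref{SGN}.

For the gravity water wave equations, Pego and Sun \cite{PS} proved linear stability of small solitary waves. With strong surface tension, Mielke \cite{Mie} proved nonlinear stability under the condition that a higher norm of the solution stays bounded. No condition of this kind is needed below.

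We borrow from \cite{FP,Miz,MPQ} the idea of combining the KdV limit with the conservation of energy. Our monotonicity formula is of the type used in \cite{MM}. The multipliers of the form $|y|$ in Section \ref{sec:thin} are inspired by \cite{LPT}, and the two-point functional used there is related to the one in \cite{GP}.

\subsection{Outline}
Section \ref{sec:der} rewrites the equations in mass coordinates, and Section \ref{sec:main} states the results. In Section \ref{sec:pre} we split the pressure into a part controlled by the energy and a part created by the thin regions of the fluid. Section \ref{sec:thin} contains the key estimate: because the pressure is positive, the effect of the second part is small after integration in time. In Section \ref{sec:mono} we deduce that the energy of the perturbation travels more slowly than the wave. The theorems are proved in Section \ref{sec:stab}.

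\section{Lagrangian formulation}\label{sec:der}

\subsection{Derivation}
Define $X(t,m)$ by $X_t=u(t,X)$ and $\int_0^{X(0,m)}h(0,x)\ud x=m$, and set
\[
(\eta,U,W,p)(t,m)=\left(h,\ u,\ -hu_x,\ \tfrac12h^2+\mathscr R\right)(t,X(t,m)).
\]
Then $X_m=1/\eta$ and $p=\frac12\eta^2+\frac13\eta^2W_t$. The system \eqref{SGN} becomes
\begin{equation}\label{lag}
\eta_t=W,\qquad U_m=-\frac{W}{\eta^2},\qquad U_t=-p_m,\qquad W_t=\frac{3p}{\eta^2}-\frac32 ,
\end{equation}
and $E=\int\left(\frac12U^2+\frac16W^2+\frac12(\eta+\eta^{-1}-2)\right)\ud m$. Differentiating the second equation in time gives the known elliptic equation for the pressure (see for instance \cite{GNST}),
\[
-p_{mm}+3\eta^{-4}p=2\eta^{-3}W^2+\tfrac32\eta^{-2}.
\]
Since $p\to\frac12$ at infinity, the maximum principle yields
\begin{equation}\label{pos}
p\geqslant0 .
\end{equation}

\subsection{The solitary waves}
Let $X_c'=1/h_c(X_c)$ and $X_c(0)=0$. In mass coordinates the wave \eqref{wave} is a function of $y=m-ct$, with
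\[
\eta_c=h_c\circ X_c,\qquad U_c=c\,(1-\eta_c^{-1}),\qquad W_c=-c\,\eta_c',\qquad p_c=\tfrac12+c\,U_c\geqslant\tfrac12 .
\]
Throughout the paper $\eps>0$ is small and
\[
c_0=1+\tfrac16\eps^2,\qquad c=1+\tfrac16\eps^2k,\qquad |c-c_0|\leqslant\eps^4,\qquad Y=\eps y .
\]
We also set
\[
Q_k(Y)=3k\sech^2(\sqrt k\,Y/2),\qquad \varphi=\e^{-9|Y|/10},\qquad \omega=\e^{-2|Y|/5}.
\]
The function $\eps X_c(Y/\eps)-Y$ and its derivatives in $(Y,k)$ are $O(\eps^2)$. Hence, by \eqref{wave}, each of the functions $\eta_c-1$, $1-\eta_c^{-1}$, $U_c$ and $p_c-\frac12$ has the form
\begin{equation}\label{exp}
\tfrac19\eps^2\left(Q_k(Y)+O(\eps^2\varphi)\right),
\end{equation}
and this expansion can be differentiated twice in $(Y,k)$. In particular $|W_c|+|p_c'|=O(\eps^3\varphi)$. The energy of the wave is $E_c=\frac{8}{27}\eps^3(k^{3/2}+O(\eps^2))$, in the $C^1$ sense in $k$, so that
\begin{equation}\label{dEc}
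\mathrm dE_c/\mathrm dc>0 .
\end{equation}

\section{Main results}\label{sec:main}

We first recall the local theory.

\begin{thm}[\cite{Li06,Isr}]\label{thm:ex}
Let $(h_0-1,u_0)\in H^2\times H^3$ with $\inf h_0>0$. Then \eqref{SGN} has a unique maximal solution $(h-1,u)\in C([0,T_{max}),H^2\times H^3)$ with positive depth, and this solution conserves $E$.
\end{thm}

For these solutions, $\eta-1$, $U$ and $W$ are $C^1$ in time with values in $H^1$, and $p-\frac12$ is continuous with values in $H^2$. This justifies the computations below.

We measure the distance to a solitary wave with the energy density
\[
\sE_{c,x_0}=(h-h_c)^2+h\,(u-u_c)^2+h\,(hu_x-h_cu_c')^2,
\]
where $h_c$, $u_c$ and $u_c'$ are evaluated at $x-x_0$. When $h$ is bounded from above and from below, $\int\sE_{c,x_0}\ud x$ is equivalent to the squared distance in $L^2\times H^1$.

\begin{thm}[Orbital stability]\label{thm:orb}
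There exists $\bar c>1$ such that for every $c_0\in(1,\bar c)$ there are $\delta_0,C>0$ with the following property. If $(h,u)$ is a solution given by Theorem \ref{thm:ex} and
\[
\delta^2:=\int_\R\sE_{c_0,0}(0,x)\ud x\leqslant\delta_0^2,
\]
then there is a continuous function $x_0(t)$ such that
\[
\int_\R\sE_{c_0,x_0(t)}(t,x)\ud x\leqslant C\delta^2\qquad\text{for all }t\in[0,T_{max}).
\]
\end{thm}

The next theorem shows that the perturbation leaves the wave.

\begin{thm}[Local decay and asymptotic stability]\label{thm:as}
In the setting of Theorem \ref{thm:orb}, there is a $C^1$ function $c(t)$ such that $|c(t)-c_0|\leqslant C\delta$ and, for every $\ell>0$,
\begin{equation}\label{decay}
\int_0^{T_{max}}\!\!\int_{|x-x_0(t)|\leqslant \ell}\sE_{c(t),x_0(t)}\ud x\ud t\leqslant C(c_0,\ell)\,\delta^2 .
\end{equation}
If $T_{max}=+\infty$, then $c(t)$ and $x_0(t)/t$ converge to the same limit $c_\infty$, and
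\begin{equation}\label{conv}
\lim_{t\to+\infty}\int_{x>c_*t}\sE_{c_\infty,x_0(t)}\ud x=0,
\end{equation}
where $c_*\in(1,c_\infty)$ depends only on $c_0$.
\end{thm}

\begin{rem}
The constants $\delta_0$ and $C$ depend only on $c_0$. They are independent of $T_{max}$, of $\inf h$, of $\sup h$ and of the Sobolev norms of the solution, including at $t=0$.
\end{rem}

\begin{rem}
As for the Camassa--Holm equation \cite{CS}, stability is understood on the interval of existence. We do not claim that $T_{max}=+\infty$. Only the last assertion of Theorem \ref{thm:as} assumes it. Waves of large amplitude are not covered.
\end{rem}

\section{Preliminaries}\label{sec:pre}

Four parameters are chosen, in this order: a large number $n$ (in Lemma \ref{lem:thin}), a large number $\Lambda$ (in Lemma \ref{lem:close}), a small $\eps$, and a small $\delta_1\leqslant\eps^{10}$. The constants in $\lesssim$ and $O(\cdot)$ depend only on $n$. Constants written $C_\eps$ may depend also on $\Lambda$ and $\eps$. Unless another measure is shown, $\int$ is the integral over $m\in\R$ and $\iint$ is the integral over $(t,m)\in[0,T]\times\R$, where $T<T_{max}$.

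\subsection{The linearised KdV equation}
Let
\[
\mathcal A_0=\partial_Y(1-\partial_Y^2-Q_1),\qquad Q_{(1)}=\partial_YQ_1,\qquad Q_{(2)}=\partial_kQ_k|_{k=1}.
\]

\begin{lem}[Pego and Weinstein {\cite[Sections 2--4]{PW}}]\label{lem:PW}
The operator $\mathcal A=\e^{Y/8}\mathcal A_0\e^{-Y/8}$, with domain $H^3$, generates a strongly continuous semigroup on $L^2$. Zero is an isolated eigenvalue, and its generalised eigenspace is spanned by $\e^{Y/8}Q_{(1)}$ and $\e^{Y/8}Q_{(2)}$. If $\Pi$ is the complementary spectral projection, then $\|\e^{\tau\mathcal A}\Pi\|_{L^2\to L^2}\lesssim\e^{-\nu\tau}$ for some $\nu>0$ and all $\tau\geqslant0$.
\end{lem}

The same bound holds in $H^{-6}$. Indeed, for large $\lambda$ the operator $(\lambda-\mathcal A)^{-2}$ is an isomorphism from $H^{-6}$ onto $L^2$ that commutes with $\Pi$ and with the semigroup.

\subsection{Splitting of the pressure}
Fix a smooth function $\chi:(0,\infty)\to[0,1]$ and a number $\eta_*>0$ such that
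\begin{equation}\label{chi}
\chi=1\ \text{on }(0,\eta_*],\qquad \chi=0\ \text{on }[n^{-2},\infty),\qquad |\chi'(\eta)|\leqslant n^{-4}\eta^{-1}.
\end{equation}
This is possible because $1/\eta$ is not integrable at $0$. Fix also a smooth function $A$ such that $0\leqslant A(\eta)\leqslant\eta^{-2}$, $A(\eta)=\eta^{-2}$ for $\eta\geqslant\eta_*$, and $A=0$ near $0$. Put
\[
V(\eta)=\int_\eta^\infty A,\qquad a=\frac{A(\eta)}{\eta^2},\qquad L=-\partial_m^2+3a .
\]
Thus $V(\eta)=1/\eta$ for $\eta\geqslant\eta_*$. The operator $L:H^2\to L^2$ is invertible, since $a\geqslant0$ and $a\to1$ at infinity. We define
\begin{equation}\label{defz}
\sigma=(A-\eta^{-2})W=U_m+AW,\qquad z=L^{-1}\sigma,\qquad P=p-z_t .
\end{equation}
The source $\sigma$ is supported in the thin region $\{\eta\leqslant\eta_*\}$. By \eqref{lag}, $\sigma_t=Lp+A'W^2-\frac32A$. It follows that
\begin{gather}
LP=\tfrac32A-A'W^2+3a_tz,\label{eqP}\\
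(U+z_m)_t=-P_m,\qquad V(\eta)_t=(U+z_m)_m-3az.\label{slow}
\end{gather}
The effect of the thin region will be measured by
\[
\sZ=(1+p)\left(|z|+|z_m|\right)+p\,\eta^{-2}(1+|W|)\,\mathbf 1_{\eta\leqslant\eta_*}\geqslant0 .
\]

\subsection{The perturbation}
Given $c$ and $\gamma$, we write $\tilde\eta,\tilde U,\tilde W,\tilde p$ for $\eta_c,U_c,W_c,p_c$ evaluated at $y=m-\gamma$. From now on $Y=\eps(m-\gamma)$. We set $s=\tilde\eta-1$ and
\begin{gather*}
v=U-\tilde U,\qquad w=W-\tilde W,\qquad \zeta=\eta-\tilde\eta,\qquad \xi=\frac{\zeta}{\tilde\eta\sqrt\eta},\\
r=V(\tilde\eta)-V(\eta),\qquad q=P-\tilde p .
\end{gather*}
Let $K=(1-\frac13\partial_m^2)^{-1}$, whose kernel is $\frac{\sqrt3}2\e^{-\sqrt3|m|}$, and let $\bar\xi=K\xi$. We define
\begin{gather*}
\sH=\tfrac12v^2+\tfrac16w^2+\tilde p\,\xi^2,\qquad H=\int\sH,\qquad N^2=\int\omega\sH,\\
\sD=\eps^2\sH+(v-\bar\xi)^2+w^2+(\xi-\bar\xi)^2+\bar\xi_m^2 .
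\end{gather*}
Here $\sH$ is the relative energy density. The density $\sD$ is of size $\eps^2\sH$ for waves of length $1/\eps$ that move to the right, and it is larger for short waves and for waves that move to the left. We work under the bootstrap assumption
\begin{equation}\label{boot}
|c-c_0|\leqslant\eps^4,\qquad H\leqslant\delta_1^2 .
\end{equation}

Since $\xi$ need not be small pointwise, we use local averages. For a function $f$ and a density $j\geqslant0$, let
\[
[f](m)=\int_m^{m+1}|f|,\qquad \av{j}=\big(\e^{-|\cdot|}*j\big)^{1/2}.
\]
Then
\[
[v]+[w]+[\xi]+|\bar\xi|\lesssim\av\sH\leqslant\delta_1,\qquad [\sH]\lesssim\delta_1\av\sH,\qquad \eps\av\sH\leqslant\av\sD\lesssim\av\sH .
\]
A \emph{weight} is a positive bounded function $\theta(t,m)$ with $|\theta_t|+|\theta_m|\leqslant10\eps\theta$. For every weight we have $\int\theta\av j^2\lesssim\int\theta j$ and $\int\theta\sD\lesssim\int\theta\sH$.

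\begin{lem}\label{lem:ell}
Under \eqref{boot}, we have
\begin{gather}
[1-a]+[a_t]\lesssim\eps^2,\qquad |z|+|q|+|q_m|\lesssim\av\sH,\label{ell1}\\
q-\tfrac13q_{mm}=r+s(4q-r)+R,\qquad [R]\lesssim\eps^3\av\sH,\label{ell2}\\
|q-\bar\xi|\lesssim(\eps^2\varphi+\eps^3)\av\sH,\label{ell3}\\
|z|+|z_m|\lesssim\av\sD+\sD^{1/2},\qquad [q-\bar\xi]+[r-\bar\xi]+[v+z_m-\bar\xi]\lesssim\av\sD.\label{ell4}
\end{gather}
\end{lem}

\begin{proof}
If $\eta\notin[\frac12,2]$, then $\xi^2\gtrsim\eta+\eta^{-1}$. Hence, for each of the bounded functions $G=A,A',a,V$,
\begin{equation}\label{taylor}
|G(\eta)-G(\tilde\eta)|\lesssim|\xi|,\qquad |G(\eta)-G(\tilde\eta)-G'(\tilde\eta)\zeta|+|\zeta-\tilde\eta^{3/2}\xi|\lesssim\xi^2 .
\end{equation}
As $|a_t|\lesssim|W|\lesssim\eps^3+|w|$, the first bound in \eqref{ell1} follows.

Let $\rho\geqslant0$ satisfy $\rho(m')\leqslant\e^{|m-m'|}\rho(m)$, as $\av j$ and $\varphi\av j$ do. If $[f]\leqslant\rho$, then $|Kf|+|\partial_mKf|\lesssim\rho$. Suppose now that $f$ is bounded and that $Lf=f_0+\partial_mf_1$ with $[f_0]+[f_1]\leqslant\rho$. Then
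\[
f=K\left((1-a)f+\tfrac13(f_0+\partial_mf_1)\right).
\]
Estimate $\sup|f|/(\rho+\iota)$ from this formula, using $[1-a]\lesssim\eps^2$, and let $\iota\downarrow0$. This gives $|f|\lesssim\rho$. If $f_1=0$, it also gives $|f_m|\lesssim\rho$.

Since $\tilde U_m=-A(\tilde\eta)\tilde W$, we have
\[
\sigma-v_m-w=(A(\eta)-1)w+(A(\eta)-A(\tilde\eta))\tilde W,
\]
so $[\sigma-v_m-w]\lesssim\eps^2\av\sH$. Therefore $|z|\lesssim\av\sH$, and both $z-\frac13K(v_m+w)$ and its $m$-derivative are $O(\eps^2\av\sH)$. Writing $v_m=(v-\bar\xi)_m+\bar\xi_m$ and using $\partial_m^2K=3(K-1)$, we obtain the first bound in \eqref{ell4}.

The solitary wave satisfies \eqref{eqP} with $z=0$. By subtraction,
\[
Lq=\tfrac32\big(A(\eta)-A(\tilde\eta)\big)-3\tilde p\big(a(\eta)-a(\tilde\eta)\big)-\big(A'(\eta)W^2-A'(\tilde\eta)\tilde W^2\big)+3a_tz .
\]
By \eqref{taylor}, the right-hand side is $(12\tilde p\tilde\eta^{-3}-3\tilde\eta^{-1})r+R'$ with $[R']\lesssim\eps^3\av\sH$. This completes the proof of \eqref{ell1}. Next, \eqref{ell2} follows from
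\[
12\tilde p\tilde\eta^{-3}-3\tilde\eta^{-1}=3-3s+O(\eps^4),\qquad a=1-4s+O(\eps^4+|\xi|).
\]
Finally, $|r-\xi|\lesssim\eps^2\varphi|\xi|+\xi^2$. Applying $K$ to \eqref{ell2} gives \eqref{ell3}, and the rest of \eqref{ell4} follows.
\end{proof}

\subsection{Modulation}
The part of the perturbation that moves to the right is
\[
f=v+z_m+r=\eps^{1/2}F(\tau,Y),\qquad \tau=\tfrac16\eps^3t .
\]
By Lemma \ref{lem:ell}, $[f]\lesssim\av\sH$. Fix $g_1,g_2\in C_c^\infty(-1,1)$ with $\int g_iQ_{(j)}\ud Y=\delta_{ij}$. We will choose $c(t)$ and $\gamma(t)$ so that
\begin{equation}\label{orth}
\int Fg_1\ud Y=\int Fg_2\ud Y=0 .
\end{equation}
Until the end of Lemma \ref{lem:close}, we assume that $c$ and $\gamma$ are $C^1$ and satisfy \eqref{boot} and \eqref{orth} on $[0,T]$. Let
\[
\cM=\dot c\,\partial_c-(\dot\gamma-c)\,\partial_y,\qquad b_1=\tfrac43\eps^{-1/2}(\dot\gamma-c),\qquad b_2=-8\eps^{-7/2}\dot c .
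\]
On the profiles, $\partial_t=-c\,\partial_m+\cM$. By \eqref{exp},
\begin{equation}\label{modsize}
|\cM\tilde\eta|+|\cM\tilde U|+|\cM\tilde W|+|\cM\tilde p|\lesssim\eps^{7/2}|b|\varphi .
\end{equation}

\begin{lem}\label{lem:kdv}
We have
\begin{equation}\label{bbound}
|b|\lesssim\eps^{-7/2}N,\qquad |b|^2\lesssim\int\omega(\sH+\sZ),\qquad |\dot\gamma-c_0|\leqslant2\eps^4 .
\end{equation}
Moreover,
\begin{equation}\label{kdv}
F_\tau=\mathcal A_0F+b_1\Phi_1+b_2\Phi_2+R_0+\partial_YR_1+\partial_Y^3R_3,
\end{equation}
where $\Phi_j=Q_{(j)}+O(\eps^2\varphi)$ and, as functions of $m$, $[R_j]\lesssim\eps^{-1/2}\av{\sD+\sZ}$.
\end{lem}

\begin{proof}
By \eqref{slow} and \eqref{ell2},
\[
f_t+\partial_m\left(f+\tfrac13q_{mm}+s(4q-r)+R\right)=3az-\cM(\tilde U-\tilde\eta^{-1}).
\]
By \eqref{ell4}, $[q-\frac12f]+[r-\frac12f]\lesssim\av\sD$. Also $s=\frac19\eps^2Q_1+O(\eps^4)$. Hence the flux is
\[
f+\tfrac16f_{mm}+\tfrac16\eps^2Q_1f+\tfrac13(q-\tfrac12f)_{mm}+R'',\qquad [R'']\lesssim\eps^2\av\sD .
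\]
We pass to the variables $(\tau,Y)$, multiply by $6\eps^{-7/2}$ and use \eqref{exp}. This gives \eqref{kdv} with
\[
R_0=18\eps^{-7/2}az,\qquad [R_1]+[R_3]\lesssim\eps^{-1/2}\av\sD,
\]
and with the additional term $6\eps^{-2}(\dot\gamma-c_0)F_Y$ on the right.

Test this equation against $g_1$ and $g_2$. By \eqref{orth}, the left-hand side gives zero, so
\[
|b|\lesssim N+\eps^{-3/2}|b|N+\eps^{-7/2}\sup_{|Y|\leqslant1}|z| .
\]
The second term is absorbed because $N\leqslant\delta_1\leqslant\eps^{10}$. On $|Y|\leqslant1$ we have $|z|\lesssim\av\sH\lesssim N$. Everywhere we have $z^2\lesssim\delta_1([z]+[z_m])\lesssim\delta_1\av\sZ^2$. These bounds give \eqref{bbound} and the estimate of $R_0$. The additional term can now be included in $\partial_YR_1$.
\end{proof}

\section{The thin region}\label{sec:thin}

The pressure $z_t$ is not controlled by the energy at a fixed time. However, \eqref{pos} gives the one-sided bounds $W_t\geqslant-\frac32$ and $z_t\geqslant-P$. These are enough for an estimate integrated in time.

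\begin{lem}\label{lem:thin}
One can choose $n$ such that, for small $\eps$ and every weight $\theta$,
\[
\iint\theta\sZ\leqslant C\sup_{[0,T]}\int\theta\sH+10^{-3}\iint\theta\sD,
\]
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
In this proof $C_0$ denotes constants that do not depend on $n$. By \eqref{ell1}, for small $\eps$,
\begin{equation}\label{small}
|P-\tfrac12|+|P_m|+|z|+[1-a]+[a_t]\leqslant\eps .
\end{equation}
Let
\begin{gather*}
B=\sup_{[0,T]}\int\theta\sH+\eps\iint\theta\sD,\qquad \Sigma=\iint\theta\,p\,\eta^{-2}(1+|W|)\,\mathbf 1_{\eta\leqslant\eta_*},\\
Z_1=\iint\theta\,(|z|+|z_m|),\qquad Z_2=\iint\theta\,p\,(|z|+|z_m|).
\end{gather*}
These quantities are finite, since $\sigma$ has compact support in $m$ and $z$ decays exponentially. Note that $\iint\theta p|\sigma|\leqslant\Sigma$. An integration by parts in time shows that
\begin{equation}\label{ibp}
\int\theta|G|\lesssim\int\theta\sD\ \text{ for all }t\quad\Longrightarrow\quad\Big|\iint\theta\,G_t\Big|\lesssim B .
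\end{equation}
By \eqref{ell4}, this applies to all the quadratic expressions in $z$ and $z_m$ used below. We will also use $\sup_{[m,m+1]}|z|\leqslant[z]+[z_m]$ and the same inequality for $z^2$.

\medskip
\emph{Step 1: the estimate of $\Sigma$.}
Let $g$ be even and continuous, with $|g|\leqslant1$, $g=1$ on $[-n,n]$, $g=0$ outside $[-3n,3n]$, and $\int_0^{3n}(1+\lambda)g(\lambda)\ud\lambda=0$. Define
\[
\Psi(\eta,W)=\int_0^W(1+|\lambda|)\big(1-(1-\chi(\eta))\,g(\lambda)\big)\ud\lambda .
\]
Then $0\leqslant\Psi_W\leqslant2(1+|W|)$, and $\Psi_W=1+|W|$ when $\eta\leqslant\eta_*$. Moreover $\Psi_\eta=0$ for $|W|\geqslant3n$, so \eqref{chi} gives $|W\Psi_\eta|\leqslant C_0/(n\eta)$.

The function $\Psi$ and its derivatives vanish unless $W^2+\eta^{-1}\geqslant n^2$. Since $\tilde W$ and $\bar\xi$ are small, we always have $W^2+\eta^{-1}\leqslant C_0(1+\sD)$. For large $n$ it follows that
\[
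n^2\leqslant W^2+\eta^{-1}\leqslant C_0\sD\qquad\text{on the support of }\Psi .
\]
Hence $|\Psi|\leqslant C_0\sD$ and $\Psi_W+|W\Psi_\eta|\leqslant C_0\sD/n$. By \eqref{lag},
\[
3p\,\eta^{-2}\Psi_W=\Psi_t+\tfrac32\Psi_W-W\Psi_\eta .
\]
Using \eqref{pos} and \eqref{ibp}, we obtain
\begin{equation}\label{S1}
\Sigma\leqslant CB+\frac{C_0}n\iint\theta\sD .
\end{equation}

\emph{Step 2: the estimate of $p|z|$.}
Let $z^+(t,m)=z(t,m+1)$. Since $z_t=p-P$ and $z^+_t\geqslant-1$,
\[
\tfrac12\partial_t\big((z+z^+)|z+z^+|+z|z|\big)\geqslant p\,\big(|z+z^+|+|z|\big)-C_0\big(|z|+|z^+|\big).
\]
Therefore
\begin{equation}\label{S2}
\iint\theta\,p\,(|z|+|z^+|)\leqslant CB+C_0Z_1 .
\end{equation}
We also have
\[
|1-a|\,p\,|z|\leqslant\tfrac12\partial_t\big(|1-a|\,z|z|\big)+\tfrac12|a_t|z^2+|1-a|\,P\,|z|,
\]
so that, by \eqref{small},
\begin{equation}\label{S2b}
\iint\theta\,|1-a|\,p\,|z|\leqslant CB+C_0\,\eps Z_1 .
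\end{equation}
As $z_{mm}=3az-\sigma$, we deduce that
\begin{equation}\label{S2c}
\iint\theta\,p\,|z_{mm}|\leqslant CB+C_0(Z_1+\Sigma).
\end{equation}

\emph{Step 3: the estimate of $Z_2$.}
On the strip $S=\{m<m'<m+1\}$, let
\[
\kappa=1-(m'-m),\qquad \Delta=z_m(t,m')-z_m(t,m),\qquad \theta=\theta(t,m).
\]
We have $\frac12(\Delta|\Delta|)_t\geqslant|\Delta|\,(p_m(m')-p_m(m))-2\eps|\Delta|$. The function $\kappa|\Delta|$ vanishes on both sides of $S$. Integrating by parts in $m'$ and in $m$, we find
\begin{align*}
\int_S\theta\kappa|\Delta|\big(p_m(m')-p_m(m)\big)
&=\int_S\theta|\Delta|\,p(m')+\int_S(\theta+\kappa\theta_m)|\Delta|\,p(m)\\
&\quad-\int_S\theta\kappa\sgn(\Delta)\big((pz_{mm})(m')+(pz_{mm})(m)\big).
\end{align*}
The first term on the right is nonnegative, and $\theta+\kappa\theta_m\geqslant\theta/2$. We integrate in time and use \eqref{ibp} and \eqref{S2c}. This gives
\[
\int_0^T\!\!\int_S\theta\,p(m)\,|\Delta|\leqslant CB+C_0(Z_1+\Sigma).
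\]
Since $z_m(m)=z^+(m)-z(m)-\int_m^{m+1}\Delta\ud m'$, this and \eqref{S2} yield
\begin{equation}\label{S3}
Z_2\leqslant CB+C_0(Z_1+\Sigma).
\end{equation}

\emph{Step 4: the estimate of $Z_1$.}
Let $\alpha=\sqrt3\,z\pm z_m$. Then
\[
\sqrt3\,\alpha\mp\alpha_m=\sigma+3(1-a)z,\qquad \alpha_t=(\sqrt3\pm\partial_m)(p-P).
\]
Consequently
\[
\tfrac12(\alpha|\alpha|)_t+(\sqrt3\,P\pm P_m)\,|\alpha|=\pm(p|\alpha|)_m+p\sgn(\alpha)\big(\sigma+3(1-a)z\big).
\]
By \eqref{small}, $\sqrt3P\pm P_m\geqslant\frac12$. We multiply by $\theta$, integrate, and add the results for the two signs. With \eqref{S2b}, we get
\[
Z_1\leqslant CB+C_0\Sigma+C_0\,\eps\,(Z_1+Z_2).
\]
Together with \eqref{S3}, this gives $Z_1+Z_2\leqslant CB+C_0\Sigma$ for small $\eps$. By \eqref{S1},
\[
\iint\theta\sZ\leqslant C\sup_{[0,T]}\int\theta\sH+\Big(\frac{C_0}n+C\eps\Big)\iint\theta\sD .
\]
We fix $n$ large and then take $\eps$ small.
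\end{proof}

\section{Monotonicity of the relative energy}\label{sec:mono}

\begin{pro}\label{pro:mono}
Let $\Theta$ be a smooth bounded function such that
\[
0<\Theta'\leqslant\Theta,\qquad |\Theta''|\leqslant\tfrac12\Theta',\qquad |\Theta'''|\leqslant\tfrac14\Theta',
\]
and let $\mu(t)$ be a $C^1$ function with $1+\frac17\eps^2\leqslant\dot\mu\leqslant2$. Set
\[
\psi=\Theta\big(\eps(m-\mu(t))\big),\qquad \vartheta=\Theta'\big(\eps(m-\mu(t))\big).
\]
Then
\begin{equation}\label{mono}
\sup_{[0,T]}\int\psi\sH+\eps\iint\vartheta\,(\sD+\sZ)\lesssim\int\psi\sH\Big|_{t=0}+\eps^3\iint\psi\varphi\,\big(\sH+\eps|b|^2\big).
\end{equation}
\end{pro}

\begin{proof}
\emph{Step 1: the relative energy identity.}
We have $\xi^2=\eta^{-1}-\tilde\eta^{-1}+\zeta\tilde\eta^{-2}$, so that
\[
\partial_\eta\xi^2=\tilde\eta^{-2}-\eta^{-2},\qquad \partial_{\tilde\eta}\xi^2=-2\zeta\tilde\eta^{-3}.
\]
If $\cM=0$, then \eqref{lag} gives
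\[
\left(\tfrac12v^2+\tfrac16w^2\right)_t+\big((p-\tilde p)v\big)_m=(p\tilde W-\tilde pW)(\tilde\eta^{-2}-\eta^{-2}).
\]
Adding $(\tilde p\xi^2)_t$ and the modulation terms, we obtain in general
\begin{align*}
\sH_t+\big((p-\tilde p)v\big)_m&=\tilde W\big(p(\tilde\eta^{-2}-\eta^{-2})-2\tilde p\,\zeta\tilde\eta^{-3}\big)-c\,\tilde p_m\xi^2\\
&\quad-v\,\cM\tilde U-\tfrac13w\,\cM\tilde W-2\tilde p\,\zeta\tilde\eta^{-3}\cM\tilde\eta+\xi^2\cM\tilde p .
\end{align*}
Let $d=A(\tilde\eta)-A(\eta)$. Since $p=\tilde p+q+z_t$, the factor of $\tilde W$ is equal to
\[
z_t\,d+q\,d+\tilde p\,(d-2\zeta\tilde\eta^{-3})-p\,(\eta^{-2}-A(\eta)).
\]
By \eqref{ell1}, \eqref{taylor}, \eqref{modsize} and Young's inequality,
\begin{equation}\label{rel}
\sH_t+\big((q+z_t)v\big)_m=z_t\tilde Wd+O\Big(\eps^3\varphi\,\big(\sH+\av\sH^2+\sZ+\eps|b|^2\big)\Big).
\end{equation}

\emph{Step 2: the terms containing $z_t$.}
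The functions $\psi$, $\vartheta$ and $\psi\varphi$ are weights. Define
\[
J_1=\eps\int\vartheta\,z\,(v+z_m),\qquad J_2=\int\psi\,z\,\tilde Wd .
\]
By Lemma \ref{lem:ell}, $|J_1|+|J_2|\lesssim\eps\int\psi\sH$. By \eqref{slow}, $(v+z_m)_t=-q_m-\cM\tilde U$. Hence
\[
\eps\int\vartheta z_tv-\dot J_1=\eps\int\vartheta\big(-z_tz_m+z\,(q_m+\cM\tilde U)\big)-\eps\int\vartheta_t\,z\,(v+z_m)\leqslant2\eps\int\vartheta\sZ .
\]
Here we used $|z_t|\leqslant1+p$, and the fact that $|q_m|$, $|\cM\tilde U|$ and $[v+z_m]$ are smaller than $\eps$. Since $[(\psi\tilde Wd)_t]\lesssim\eps^3\psi\varphi$, we also have
\[
\Big|\int\psi z_t\tilde Wd-\dot J_2\Big|\lesssim\eps^3\int\psi\varphi\sZ .
\]
We multiply \eqref{rel} by $\psi$, integrate, and replace $q$ by $\bar\xi$ using \eqref{ell3}. The result is
\begin{align}
\frac{\mathrm d}{\mathrm dt}\Big(\int\psi\sH-J_1-J_2\Big)+\eps\int\vartheta\,(\dot\mu\sH-\bar\xi v)
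&\leqslant2\eps\int\vartheta\sZ+C\eps^2\int\vartheta\sD\notag\\
&\quad+C\eps^3\int\psi\varphi\,\big(\sH+\sZ+\eps|b|^2\big).\label{vir}
\end{align}

\emph{Step 3: coercivity.}
Since $\tilde p\geqslant\frac12$ and $\xi=\bar\xi-\frac13\bar\xi_{mm}$,
\[
\sH-\bar\xi v\geqslant\tfrac12(v-\bar\xi)^2+\tfrac16w^2+\tfrac12(\xi-\bar\xi)^2+\tfrac13\bar\xi_m^2-\tfrac16(\bar\xi^2)_{mm}.
\]
Moreover $|\vartheta_{mm}|\leqslant\frac14\eps^2\vartheta$ and $\bar\xi^2\leqslant3\sH+3(\xi-\bar\xi)^2$. As $\frac17-\frac18=\frac1{56}$, we obtain
\[
\int\vartheta\,(\dot\mu\sH-\bar\xi v)\geqslant\frac1{56}\int\vartheta\sD .
\]
We now integrate \eqref{vir} in time and apply Lemma \ref{lem:thin} with $\theta=\vartheta$ and with $\theta=\psi\varphi$. The terms containing $\sZ$ are bounded by
\[
C\eps\sup_{[0,T]}\int\psi\sH+\frac{\eps}{500}\iint\vartheta\sD+C\eps^3\iint\psi\varphi\sH .
\]
The first two terms are absorbed by the left-hand side. A last application of Lemma \ref{lem:thin} bounds $\eps\iint\vartheta\sZ$, and \eqref{mono} follows.
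\end{proof}

For later use, note that Steps 1 and 2 with $\psi=1$ give
\begin{equation}\label{Hdot}
\Big|\frac{\mathrm d}{\mathrm dt}(H-J_2)\Big|\lesssim\int\omega\,(\sH+\sZ),\qquad |J_2|\lesssim N^2 .
\end{equation}

\section{Stability results}\label{sec:stab}

It remains to bound the last term of \eqref{mono}, which is localised on the wave. We place the front of $\psi$ at $Y=\Lambda$, far ahead of the wave, which gains a factor $\e^{-\Lambda/2}$. We then apply Lemma \ref{lem:PW} to $F$ cut off at the same place, which loses only a factor $\e^{\Lambda/4}$. Let $\Theta_0(Y)=(1+\e^{-Y/2})^{-1}$.

\begin{lem}\label{lem:close}
If $\eps$ is small enough and \eqref{boot}, \eqref{orth} hold on $[0,T]$, then
\begin{equation}\label{close}
\sup_{[0,T]}H+\eps^3\iint\omega\,(\sH+\sZ)\leqslant C\,H(0),
\end{equation}
with an absolute constant $C$.
\end{lem}

\begin{proof}
\emph{Step 1: monotonicity.}
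We apply Proposition \ref{pro:mono} with $\mu=\gamma$ and
\[
\Theta(Y)=\Theta_0(Y-\Lambda)+\e^{-\Lambda/2}\big(1+\Theta_0(Y/2)\big).
\]
Then
\[
\e^{-\Lambda/2}\leqslant\psi\leqslant3,\qquad \psi\varphi\lesssim\e^{-\Lambda/2}\omega,\qquad \vartheta\gtrsim\e^{-|Y-\Lambda|/2}+\e^{-\Lambda/2}\e^{-|Y|/4}.
\]
Let $D=\eps\iint\vartheta(\sD+\sZ)$ and $I=\eps^3\iint\omega(\sH+\sZ)$. By \eqref{mono} and \eqref{bbound},
\begin{equation}\label{A}
\e^{-\Lambda/2}\sup_{[0,T]}H+D\lesssim H(0)+\e^{-\Lambda/2}I,\qquad \int|b|^2\ud\tau\lesssim I\lesssim\e^{\Lambda/2}D .
\end{equation}
We must improve the last inequality. We may assume that $\eps^2\e^\Lambda\leqslant1$.

\medskip
\emph{Step 2: the linear estimate.}
Sobolev norms are now taken in the variable $Y$. Suppose that $[R]\lesssim\eps^{-1/2}\av j$, and that a function $\beta_0(Y)$ and its derivatives up to order $4$ are $O(\theta^{1/2})$ for some weight $\theta$. Then
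\begin{equation}\label{neg}
\|\beta_0\,\partial_Y^iR\|_{H^{-6}}^2\lesssim\int\theta j\qquad(0\leqslant i\leqslant3).
\end{equation}
To see this, test against $g\in H^6$ and integrate by parts. Then divide the $Y$-axis into intervals $I_l$ of length $\eps$, and use the Cauchy--Schwarz inequality with the bound $\sum_l\eps\sup_{I_l}|g|^2\lesssim\|g\|_{H^1}^2$, applied to $g$ and to its derivatives.

Let $\chi_\Lambda$ be a translate of a fixed smooth function, equal to $1$ for $Y\leqslant\Lambda$ and to $0$ for $Y\geqslant\Lambda+1$. By \eqref{kdv}, the function $G=\e^{Y/8}\chi_\Lambda F$ solves $G_\tau=\mathcal AG+S_1+S_2+S_3$, where
\begin{gather*}
S_1=\e^{Y/8}(\chi_\Lambda\mathcal A_0-\mathcal A_0\chi_\Lambda)F,\qquad S_2=\e^{Y/8}\chi_\Lambda(b_1\Phi_1+b_2\Phi_2),\\
S_3=\e^{Y/8}\chi_\Lambda(R_0+\partial_YR_1+\partial_Y^3R_3).
\end{gather*}
The coefficients of the differential operator in $S_1$ are $O(\e^{\Lambda/8})$ and are supported in $[\Lambda,\Lambda+1]$. We use \eqref{neg} with $\theta=\e^{\Lambda/4}\vartheta$ for $S_1$, and with $\theta=\e^\Lambda\vartheta$ for $S_3$:
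\[
\int\|S_1\|_{H^{-6}}^2\ud\tau\lesssim\eps^3\e^{\Lambda/4}\iint\vartheta\sH\leqslant\e^{\Lambda/4}D,\qquad
\int\|S_3\|_{H^{-6}}^2\ud\tau\lesssim\eps^2\e^\Lambda D\leqslant D .
\]
Since $\Pi(\e^{Y/8}Q_{(j)})=0$, we have $\|\Pi S_2\|_{L^2}\lesssim(\e^{-\Lambda/2}+\eps^2)|b|$. So \eqref{A} gives $\int\|\Pi S_2\|_{L^2}^2\ud\tau\lesssim D$. By \eqref{neg}, we also have $\|G(0)\|_{H^{-6}}^2\lesssim\e^{\Lambda/4}H(0)$.

Finally, write $G=\Pi G+\e^{Y/8}(\lambda_1Q_{(1)}+\lambda_2Q_{(2)})$. By \eqref{orth}, $\lambda_j=-\int\e^{-Y/8}g_j\,\Pi G\ud Y$, and hence $\|G\|_{H^{-6}}\lesssim\|\Pi G\|_{H^{-6}}$. Lemma \ref{lem:PW} and Duhamel's formula now yield
\begin{equation}\label{B}
\int\|G\|_{H^{-6}}^2\ud\tau\lesssim\e^{\Lambda/4}\big(H(0)+D\big).
\end{equation}

\emph{Step 3: interpolation.}
Write $\bar\xi=\eps^{1/2}\Xi(\tau,Y)$. Since $\sH\lesssim\bar\xi^2+\sD$ and $\eps^2\bar\xi^2+\bar\xi_m^2\lesssim\sD$,
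\begin{equation}\label{C}
I\lesssim\iint\omega\,\Xi^2\ud Y\!\ud\tau+D,\qquad \iint\vartheta\,(\Xi^2+\Xi_Y^2)\ud Y\!\ud\tau\lesssim D .
\end{equation}
For $Y\geqslant\Lambda$ we have $\omega\lesssim\e^{7\Lambda/20}\vartheta$. This region therefore contributes $O(\e^{7\Lambda/20}D)$ to $I$.

For $Y\leqslant\Lambda$ we have $\omega\Xi^2\lesssim\Xi_1^2$, where $\Xi_1=\sech(Y/5)\chi_\Lambda\Xi$. By \eqref{C},
\[
\int\|\Xi_1\|_{H^1}^2\ud\tau\lesssim\e^{\Lambda/2}D .
\]
The function $\e^{-Y/8}\sech(Y/5)$ is bounded with all its derivatives, and $[F-2\Xi]\lesssim\eps^{-1/2}\av\sD$ by \eqref{ell4}. Thus \eqref{neg} and \eqref{B} give
\[
\int\|\Xi_1\|_{H^{-6}}^2\ud\tau\lesssim\e^{\Lambda/4}\big(H(0)+D\big).
\]
We apply the inequality $\|\Xi_1\|_{L^2}^2\leqslant\lambda\|\Xi_1\|_{H^1}^2+\lambda^{-6}\|\Xi_1\|_{H^{-6}}^2$ with $\lambda=\e^{-\Lambda/40}$, and we obtain
\[
I\lesssim\e^{19\Lambda/40}\big(H(0)+D\big).
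\]
The first inequality of \eqref{A} becomes
\[
\e^{-\Lambda/2}\sup_{[0,T]}H+D\lesssim H(0)+\e^{-\Lambda/40}D .
\]
The implicit constant does not depend on $\Lambda$. We fix $\Lambda$ large enough to absorb the last term, and \eqref{close} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orb}]
The smallness conditions on $\eps$ define $\bar c$. We fix $c_0=1+\frac16\eps^2<\bar c$.

\medskip
\emph{Step 1: the initial data.}
At $t=0$, the mass coordinates of the solution and of the wave satisfy
\[
\Big|\int_0^xh_0\ud x'-\int_0^xh_{c_0}\ud x'\Big|\leqslant\delta\sqrt{|x|}.
\]
Hence the values of $(\eta_{c_0},U_{c_0},W_{c_0})$ at $m=\int_0^xh_0\ud x'$ differ from $(h_{c_0},u_{c_0},-h_{c_0}u_{c_0}')(x)$ by at most $C_\eps\delta\,\e^{-\eps|x|/2}$. It follows that $H\leqslant C_\eps\delta^2$ for $(c,\gamma)=(c_0,0)$.

The functions $z$ and $V(\eta)$ do not depend on $(c,\gamma)$. As in the proof of Lemma \ref{lem:kdv}, the Jacobian of \eqref{orth} with respect to $(\gamma,c)$ is a fixed invertible matrix multiplied by $\mathrm{Id}+O(\eps^2)$ whenever \eqref{boot} holds. The implicit function theorem gives $(c(0),\gamma(0))$ satisfying \eqref{orth}, at a distance at most $C_\eps\delta$ from $(c_0,0)$. Since $|\partial\xi/\partial\tilde\eta|\lesssim1+|\xi|$, we still have $H(0)\leqslant C_\eps\delta^2$. The parameters extend as $C^1$ functions satisfying \eqref{orth} as long as $t<T_{max}$ and the inequalities in \eqref{boot} are strict.

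\medskip
\emph{Step 2: the bootstrap.}
On such an interval, Lemma \ref{lem:close} gives $H\leqslant C_\eps\delta^2$. Expanding the energy around the wave, we find
\begin{equation}\label{ene}
E=E_{c(t)}+H+\int\Big(\tilde Uv+\tfrac13\tilde Ww+\tfrac12(1-\tilde\eta^{-2})\zeta-(\tilde p-\tfrac12)\xi^2\Big).
\end{equation}
By \eqref{taylor}, the last integral is bounded by $C_\eps N$. Since $E$ is conserved, \eqref{dEc} implies that $|c(t)-c_0|\leqslant C_\eps\delta$. For small $\delta_0$, these bounds improve \eqref{boot}. By continuity they hold on $[0,T_{max})$, and
\begin{equation}\label{final}
\sup_{t<T_{max}}\big(H+|c-c_0|^2\big)+\int_0^{T_{max}}\!\!\int\omega\,(\sH+\sZ)\ud m\ud t\leqslant C_\eps\delta^2 .
\end{equation}

\emph{Step 3: return to the variable $x$.}
Let $x_0(t)=X(t,\gamma(t))$ and $y=m-\gamma$. Then
\[
X(t,m)-x_0-X_c(y)=\int_\gamma^m(\eta^{-1}-\tilde\eta^{-1}),\qquad |\eta^{-1}-\tilde\eta^{-1}|\lesssim|\xi|+\xi^2 .
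\]
This difference is bounded both by $C\delta_1(1+|y|)$ and by $C_\eps N\e^{|Y|/5}$. By the decay of \eqref{wave}, the functions $(h_c,u_c,-h_cu_c')(X-x_0)$ and $(\tilde\eta,\tilde U,\tilde W)$ therefore differ by at most $C_\eps N\e^{-|Y|/2}$. Using $\eta^{-1}\lesssim1+\xi^2$, we obtain
\begin{equation}\label{euler}
\sE_{c(t),x_0(t)}\ud x\leqslant C_\eps\big(\sH+N^2\e^{-|Y|}\big)\ud m .
\end{equation}
Replacing $c(t)$ by $c_0$ changes $(\int\sE\ud x)^{1/2}$ by at most $C_\eps|c(t)-c_0|$. The theorem now follows from \eqref{final}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:as}]
The energy bounds $\|h-1\|_{L^2}$, so the interval $|x-x_0|\leqslant\ell$ corresponds to a set of values of $y$ that is bounded uniformly in time. Thus \eqref{decay} follows from \eqref{final} and \eqref{euler}.

Assume now that $T_{max}=+\infty$. Let $c_1=1+\frac17\eps^2$, and fix $c_2$ and $c_*$ with
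\[
c_1<c_2<c_*<c_0-2\eps^4 .
\]
We apply Proposition \ref{pro:mono} with $\Theta=\Theta_0$ and $\mu(t)=m_0+c_1t$. By \eqref{final} and \eqref{bbound}, the function $\varphi(\sH+\eps|b|^2)$ is integrable on $[0,\infty)\times\R$. By dominated convergence, the right-hand side of \eqref{mono} tends to $0$ as $m_0\to+\infty$, uniformly in $T$. Hence
\begin{equation}\label{ahead}
\lim_{t\to+\infty}\int_{m>c_2t}\sH=0 .
\end{equation}
Since $\dot\gamma>c_*$ and $H$ is bounded, this implies that $N(t)\to0$.

By \eqref{Hdot} and \eqref{final}, $H(t)$ has a limit. Then \eqref{ene} shows that $E_{c(t)}$ has a limit, and \eqref{dEc} gives $c(t)\to c_\infty$. By \eqref{bbound}, $\dot\gamma\to c_\infty$ as well.

It remains to compare $X(t,m)$ with $m$. The energy gives $\int_J|X_m-1|\lesssim1+|J|^{1/2}$ for every interval $J$. It also shows that the mean of $X$ over $J$ moves with speed $O(|J|^{-1/2})$. Taking $J=[0,1+t]$, we get
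\[
|X(t,m)-m|\lesssim(1+t+|m|)^{1/2}.
\]
Therefore $x_0(t)/t\to c_\infty$, and $\{x>c_*t\}$ is contained in the image of $\{m>c_2t\}$ for large $t$. The limit \eqref{conv} follows from \eqref{euler}, \eqref{ahead} and the convergence of $c(t)$.
\end{proof}

\end{document}
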